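\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\F{{\mathbb F}}\def\K{{\mathbb K}}
\def\E{{\mathbb E}}\def\P{{\mathbb P}}
\def\W{{\mathcal W}}\def\G{{\mathcal G}}\def\O{{\mathcal O}}
\def\Sine{{\rm Sine}}\def\Pic{{\rm Pic}}

\title{The limiting zeta function of abelian varieties\\ over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We fix a finite field and let the dimension tend to infinity. For almost every isogeny class of abelian varieties, the zeta function, seen at the microscopic scale around a random point of the critical line, converges to a limiting characteristic polynomial of random matrix theory. The limit is the orthogonal one if the classes are counted uniformly, and the unitary one if they are weighted by the square root of a relative discriminant. We also find the asymptotic number of ordinary classes, and of all classes over a prime field. Under GRH, the unitary limit holds for simple ordinary principally polarized varieties with minimal endomorphism ring, counted uniformly.

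These results come from a general theorem comparing polynomials whose coefficients lie on a grid with a Jacobi ensemble.
\end{abstract}

\hrule
\tableofcontents
\medskip\hrule

\section{Introduction}

The characteristic polynomial of a large random matrix has a microscopic limit, which is a random entire function. If $\Sine_\beta$ is the bulk point process with intensity one, this function is
\begin{equation}\label{xi}
\xi_\beta(s):=e^{i\pi s}\lim_{B\to\infty}\prod_{x\in\Sine_\beta,\ |x|\le B}\Big(1-\frac sx\Big).
\end{equation}
Chhaibi, Najnudel and Nikeghbali \cite{CNN} constructed $\xi_2$, which they call $\xi_\infty$, from the unitary group. With Hovhannisyan and Rodgers \cite{CHNNR}, they obtained it from the other classical groups and from the GUE. For general $\beta$ see \cite{VV,LP}.

The motivation for $\xi_2$ is arithmetic. It is conjectured in \cite{CNN} that the Riemann zeta function, rescaled around a random point of the critical line and divided by its value there, converges to $\xi_2$. This would follow from the Riemann hypothesis and the GUE conjecture for the zeros \cite{So}. Over a finite field $\F_q$, Katz and Sarnak \cite{KS} proved the GUE law for most curves of large genus, provided that $q\to\infty$ first. The analogue of the Riemann case keeps $q$ fixed. There the known results on local statistics restrict the Fourier support of the test functions; see \cite{ERR}, and \cite{BDPW,MPPRW,Wang} for supports which grow with $q$.

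In this paper we obtain the full local law, and the convergence of the zeta function itself, for abelian varieties over every fixed finite field. We begin with a general statement. Let $\W=\{0\le\theta_1\le\dots\le\theta_n\le\pi\}$, put $\theta_0=0$ and $\theta_{n+1}=\pi$, and for $\theta\in\W$ write
\begin{equation}\label{P}
P_\theta(z):=\prod_{i=1}^n(1-2z\cos\theta_i+z^2)=\sum_{k=0}^{2n}c_kz^k=\exp\Big(\sum_{k\ge1}s_kz^k\Big).
\end{equation}
Both $c=(c_1,\dots,c_n)$ and $s=(s_1,\dots,s_n)$ are coordinates on $\W$, and $c_k-s_k$ is a polynomial in $s_1,\dots,s_{k-1}$. Since $\partial s_k/\partial\theta_i=2\sin k\theta_i$, we have $dc=ds=J(\theta)\,d\theta$, with
\[
J(\theta):=|\det(2\sin k\theta_i)|=\prod_i2\sin\theta_i\prod_{i<j}(2\cos\theta_i-2\cos\theta_j).
\]
For $\beta\in\{1,2\}$ let $\mu_\beta=Z_\beta^{-1}J^\beta d\theta$ be the corresponding probability measure on $\W$. Thus $\mu_2$ is the law of the eigenangles of a Haar matrix in $USp(2n)$, with $Z_2=(2\pi)^n$. The measure $\mu_1$ is a Jacobi orthogonal ensemble, and by \cite{DH}
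\[
Z_1=v_n:=\frac{2^n}{n!}\prod_{j=1}^n\Big(\frac{2j}{2j-1}\Big)^{n+1-j}.
\]

\begin{definition}
Let $R>1$ and $M\ge1$. For a nonempty set $\Gamma\subset\R^n$, let $\Gamma_k$ be its projection on the first $k$ coordinates. We call $\Gamma$ an \textbf{$(R,M)$-grid} if there are steps $0<\delta_k\le MR^{-k}$ such that, for each $k\le n$, every fibre of $\Gamma_k\to\Gamma_{k-1}$ is a coset of $\delta_k\Z$.
\end{definition}

This property is the same in the coordinates $c$ and $s$. Let $\eta_k$ be $1$ for even $k$ and $0$ for odd $k$, and let $\gamma_k$ be the Gaussian density with mean $\eta_k/k$ and variance $2/(\beta k)$. To a grid we attach
\[
\nu_\Gamma:=\frac{\delta_1\cdots\delta_n}{Z_\beta}\sum_{\theta\in\W\cap\Gamma}J(\theta)^{\beta-1}\,{\rm Dirac}_\theta,
\qquad
\Theta_k(\Gamma):=\sum_{\sigma\in\Gamma_k}\prod_{j\le k}\delta_j\gamma_j(\sigma_j),
\]
where $\sigma$ is read in the coordinates $s$. The general result is the following.

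\begin{thm}\label{general}
Fix $R>1$, $M\ge1$ and $\beta\in\{1,2\}$. The following hold as $n\to\infty$, uniformly over $(R,M)$-grids $\Gamma$.
\begin{enumerate}[(i)]
\item $\nu_\Gamma(\W)=\Theta_n(\Gamma)+o(1)$, and $\Theta_n(\Gamma)$ is bounded away from $0$ and $\infty$.
\item One can couple $\theta'$ of law $\nu_\Gamma/\nu_\Gamma(\W)$ with $\theta$ of law $\mu_\beta$ so that, with probability $1-o(1)$,
\[
\theta'_{i+1}-\theta'_i=\big(1+O(n^{-1}\log^4n)\big)(\theta_{i+1}-\theta_i)\qquad\text{for all }0\le i\le n.
\]
\item For a finite set $E\subset\W$, let $E^+$ be the set of $\theta\in\W$ such that $\max_i|\theta_i-\psi(\theta_i')|<n^{-2}$ for some $\theta'\in E$ and some diffeomorphism $\psi$ of $[0,\pi]$ with $|\psi'-1|\le n^{-1/20}$. Then
\[
\nu_\Gamma(E)\le C\mu_\beta(E^+)+\exp(-n^{1.1}).
\]
\end{enumerate}
\end{thm}

We apply this to an abelian variety $A$ of dimension $g$ over $\F_q$, where $q$ is a power of the prime $p$. Its zeta function is determined by $L_A(T)=\det(1-T\,{\rm Frob})$, and $L_A(q^{-1/2}z)=P_\theta(z)$ for some $\theta\in\W$, with $n=g$. Put $J(A)=J(\theta)$ and
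\[
\xi_A(s):=\frac{L_A\big(q^{-1/2}e^{i(\vartheta+\pi s/g)}\big)}{L_A\big(q^{-1/2}e^{i\vartheta}\big)},\qquad\vartheta\text{ uniform on }[0,2\pi].
\]
As in the conjecture of \cite{CNN}, the only randomness in $\xi_A$ is the height $\vartheta$. Given probability measures on varieties of dimension $g$, we say that \emph{$\xi_A\to\xi_\beta$ for almost all $A$} if every neighbourhood of the law of $\xi_\beta$ contains the law of $\xi_A$ with probability tending to one as $g\to\infty$. Here entire functions carry the topology of locally uniform convergence, and laws carry the weak topology. We use the same wording for the zeros.

\begin{thm}[Isogeny classes]\label{limit}
Fix $q$ and $\beta\in\{1,2\}$. Give each isogeny class of abelian varieties of dimension $g$ over $\F_q$ a probability proportional to $J(A)^{\beta-1}$. Then, for almost all $A$, the variety is simple, the zeros of $\xi_A$ converge to $\Sine_\beta$, and $\xi_A\to\xi_\beta$.
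\end{thm}

The case $\beta=1$ is the uniform measure. The weight for $\beta=2$ is, up to a constant, the square root of the ratio of the discriminants of $\Z[F,V]$ and $\Z[F+V]$, where $F$ and $V$ are Frobenius and Verschiebung. It is the archimedean factor in the number of principally polarized varieties in the class; see Section \ref{sec:pp}. For ordinary classes with this weight, Theorem \ref{general}(ii) also shows that the zeros near the central point have the same limit as for $USp(2g)$.

\begin{thm}[The number of isogeny classes]\label{count}
Fix $q$. As $g\to\infty$, the number of isogeny classes of ordinary abelian varieties of dimension $g$ over $\F_q$ is asymptotic to
\[
(1-1/p)\,\Theta_q\,v_g\,q^{g(g+1)/4}.
\]
If $q=p$, the number of all isogeny classes is asymptotic to $\Theta_p\,v_g\,p^{g(g+1)/4}$. Here
\[
\Theta_q:=\lim_{k\to\infty}\sum_{a\in\Z^k}\prod_{j\le k}\sqrt{\frac j{4\pi q^j}}\,\exp\Big(-\frac{(js_j-\eta_j)^2}{4j}\Big),
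\]
with $s_j$ defined by \eqref{P} from $c_j=a_jq^{-j/2}$. One has $|\Theta_q-1|<10^{-33}$.
\end{thm}

\begin{corollary}\label{interval}
Let $I$ be a closed interval of length $4R>4$. The number of monic integer polynomials of degree $n$ with all roots in $I$ is $(\Theta_n(\Gamma)+o(1))\,v_nR^{n(n+1)/2}$, where $\beta=1$ and $\Gamma$ is the grid of Section \ref{sec:counts}.
\end{corollary}

The last theorem replaces the weight $J$ by an actual count of varieties.

\begin{thm}[Principally polarized varieties]\label{pp}
Assume GRH for Dedekind zeta functions, and fix $q$. Put the uniform measure on the isomorphism classes of principally polarized simple ordinary abelian varieties $A$ of dimension $g$ over $\F_q$ with ${\rm End}(A)=\Z[F,V]$. Then, for almost all $A$, the zeros of $\xi_A$ converge to $\Sine_2$ and $\xi_A\to\xi_2$.
\end{thm}

The closest earlier work takes the other limit. For fixed $g$ and $q\to\infty$, DiPippo and Howe \cite{DH} counted isogeny classes by comparing lattice points with the volume $v_g$, and Vl\u adu\c t \cite{Vl} found the distribution of the angles. For fixed $q$, the bounds of \cite{DH} and of Lipnowski and Tsimerman \cite{LT} give the number of classes up to a factor $e^{O(g\log g)}$. The possible macroscopic distributions of conjugate algebraic integers are described in \cite{Sm,OS}. We know of no earlier result on the local statistics of these families for fixed $q$. Our theorems do not cover curves, and they say nothing about the Riemann zeta function. Only Theorem \ref{pp} is conditional.

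The difficulty for fixed $q$ is that the first coefficients stay discrete, while the set of admissible coefficients is not convex and has very thin parts. We therefore round along flows which move all the roots by a common diffeomorphism. Such changes of variables go back to Johansson \cite{Jo}, and were used for universality in \cite{Sh,BFG}. A related idea, constraining the first coefficients of a random matrix arithmetically, appears in a model of Sawin \cite{Sa}.

\section{From grids to random matrices: a proof of Theorem \ref{general}}

The proof has four steps. A crude count shows that the roots of nearly all grid points are equidistributed. A short heat flow separates the roots at no cost. For equidistributed and separated roots, the sums over $s_k$ with $k>\log^2n$ can be replaced by integrals. Finally, a local limit theorem treats the remaining coordinates.

\subsection{Notation and Gaussian sums}

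We write $\mu=\mu_\beta$ and $\nu=\nu_\Gamma$. Constants depend only on $R$ and $M$, and $n$ is large. Put
\[
t_k=2\sum_i\cos k\theta_i,\qquad K=\lceil\log^2n\rceil,\qquad B=\{\sigma\in\R^K:|\sigma|\le\log n\},
\]
so that $t_k=-ks_k$ for $k\ge1$. Let $\gamma(\sigma)=\prod_{k\le K}\gamma_k(\sigma_k)$. For $1\le j\le6$ we use the compact sets
\[
\G_j=\Big\{\theta:\ \max_{1\le i\le n}\Big|\theta_i-\frac{i\pi}n\Big|\le n^{-1/5+j/100},\quad\min_{0\le i\le n}(\theta_{i+1}-\theta_i)\ge n^{-14-j}\Big\}.
\]

\begin{lemma}\label{gauss}
The numbers $\Theta_k$ are bounded away from $0$ and $\infty$, and $|\Theta_k-\Theta_{k'}|\le CR^{-k/2}$ for $k\le k'\le n$. Moreover
\[
\delta_1\cdots\delta_K\sum_{\sigma\in\Gamma_K\setminus B}\gamma(\sigma)e^{|\sigma|^2/10}+\int_{B^c}\gamma(\sigma)e^{|\sigma|^2/10}d\sigma=o(1).
\]
\end{lemma}

\begin{proof}
If $f\ge0$ is unimodal, then $\delta$ times its sum over a coset of $\delta\Z$ differs from $\int f$ by at most $2\delta\max f$. For $f=\gamma_k$ this Riemann sum is thus $1+O(\delta_k\sqrt k)$, and for bounded $k$ it is also bounded below. Summing over the last coordinate first gives the claims on $\Theta_k$.

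Now take $f=\gamma_k(x)e^{x^2/8}$, whose integral is $1+O(1/k)$. The full sum and the full integral of $\gamma e^{|\sigma|^2/8}$ are then $O(K^C)$. Outside $B$ we gain a factor $\exp(-\log^2n/40)$.
\end{proof}

\subsection{Equidistribution of the roots}

\begin{proposition}\label{crude}
Under both $\nu$ and $\mu$, the set where $\max_i|\theta_i-i\pi/n|>n^{-0.19}$ has mass at most $\exp(-n^{1.15})$.
\end{proposition}

\begin{proof}
Divide $\W$ into at most $4^n$ cells according to the values $y_i=(\pi/n)\lfloor n\theta_i/\pi\rfloor$. On a given cell,
\[
|P_\theta(e^{i\varphi})|\le m(\varphi):=\prod_{i,\pm}\big(|e^{i\varphi}-e^{\pm iy_i}|+\pi/n\big).
\]
The function $\log m$ has mean $O(\log n)$ on the circle, and Lipschitz constant at most $n^2$.

Suppose first that $\min m\ge\exp(-n^{0.6})$. Then $\|\log m\|_{L^1}=O(n^{0.6})$. The nonnegative function $\log m-\log|P_\theta|$ has mean $O(\log n)$, so $\log|P_\theta(e^{i\varphi})|=\sum s_k\cos k\varphi$ also has $L^1$ norm $O(n^{0.6})$. Hence $|t_k|/k=O(n^{0.6})$ for all $k\ge1$. The Erd\H os--Tur\'an inequality with $n^{0.2}$ frequencies bounds the discrepancy of the points $\pm\theta_i$ by $O(n^{0.8})$. Such a cell does not meet the set in the statement.

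Suppose now that $\min m<\exp(-n^{0.6})$. Let $\rho_k$ be the supremum of $|c_k(\theta)-c_k(\theta')|$ over pairs in the cell which share $c_1,\dots,c_{k-1}$. For such a pair, $Q=z^{-k}(P_\theta-P_{\theta'})$ is a polynomial of degree at most $2d$, where $d=n-k$. It satisfies $Q(0)=c_k(\theta)-c_k(\theta')$ and $|Q|\le2m$ on the circle. Jensen's inequality gives $\rho_k\le n^C$.

There is also an arc of length $n^{-2}$ on which $m\le C\exp(-n^{0.6})$. Lagrange interpolation at $2d+1$ equally spaced points of this arc gives
\[
\rho_k\le n^{C(d+1)}\exp(-n^{0.6}).
\]
Thus $\rho_k+\delta_k\le\exp(-n^{0.6}/2)$ whenever $d\le n^{0.58}$.

Hadamard's inequality gives $J\le(4n)^{n/2}$, and $Z_1\ge Z_2/\max J$. So $J^{\beta-1}/Z_\beta\le e^{Cn\log n}$. Summing or integrating over $c_n,\dots,c_1$ in turn, the mass of the cell under either measure is at most
\[
e^{Cn\log n}\prod_k(\rho_k+\delta_k)\le\exp(Cn\log n-n^{1.18}/2).
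\]
It remains to add over the cells.
\end{proof}

\subsection{Separation of the roots}

Grid points may have multiple or very close roots. We remove these with a variant of de Bruijn's backward heat flow \cite{dB}, chosen so that $J$ increases.

\begin{lemma}\label{heat}
There is an invertible affine map $H$ of the coordinates $c$ with the following properties.
\begin{enumerate}[(a)]
\item $(Hc)_k-\lambda_kc_k$ depends only on $c_1,\dots,c_{k-1}$, where $1-Cn^{-8}\le\lambda_k\le1$. Also $|(Hc)_k-c_k|\le Cn^{-7}\max_{0\le j\le k}|c_j|$.
\item $H$ maps $\W$ into itself, with $J(H\theta)\ge J(\theta)$ and $|H\theta-\theta|\le2n^{-4}$. All $n+1$ gaps of $H\theta$ are at least $n^{-14}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f(\varphi)=e^{-in\varphi}P_\theta(e^{i\varphi})=\prod_i(2\cos\varphi-2\cos\theta_i)$ and $\mathcal L=\partial_\varphi^2+\cot\varphi\,\partial_\varphi$. The function $\mathcal L\cos d\varphi+d(d+1)\cos d\varphi$ is a cosine polynomial of degree less than $d$, with coefficients $O(d)$. Define $H$ by
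\[
f\mapsto e^{-\tau(\mathcal L+n(n+1))}f,\qquad\tau=n^{-10}.
\]
This gives (a). By continuity it is enough to prove (b) for interior $\theta$.

Simple roots move according to $\dot\theta_i=f''(\theta_i)/f'(\theta_i)+\cot\theta_i$, that is, $\dot\theta=2\nabla\log J$. So $J$ increases, and the trajectory stays in the interior of $\W$. Up to a constant, $J=\prod_\alpha\sin\alpha(\theta)$, where $\alpha$ runs over the $n^2$ linear forms $\theta_i$ and $(\theta_j\pm\theta_i)/2$, $i<j$. These take values in $(0,\pi)$. Hence $\log J$ is concave, and $|\dot\theta|$ does not increase with time.

For $x\in(0,\pi)$ and $x_0\in[a,\pi-a]$ we have $(x_0-x)\cot x\ge a|\cot x|-1$. Put $U=\sum_\alpha|\cot\alpha(\theta)|$ and $\theta^*_i=i\pi/(n+1)$. It follows that
\begin{equation}\label{convex}
\langle\nabla\log J,y-\theta\rangle\ge-n^2\quad(y\in\W),\qquad
\langle\nabla\log J,\theta^*-\theta\rangle\ge U/n-n^2.
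\end{equation}
Differentiating $|\theta-y|^2$, with $y$ the starting point, gives $|H\theta-\theta|^2\le4n^2\tau$. Differentiating $|\theta-\theta^*|^2$ gives $\int_0^\tau U\le Cn^2$. Since $|\nabla\log J|\le U$ and the speed does not increase, $|\nabla\log J|\le Cn^2/\tau$ at time $\tau$. The second inequality in \eqref{convex} now gives $U\le Cn^{13.5}$ at that time, which bounds the gaps from below.
\end{proof}

The map $H$ has determinant $1+o(1)$ and does not decrease $J$, so $\mu(H\W)=1-o(1)$. Also $\Gamma'=H\Gamma$ is an $(R,M)$-grid, with steps $\lambda_k\delta_k$. Combined with Proposition \ref{crude}, this yields
\begin{equation}\label{good}
\mu(\G_1)=1-o(1),\qquad H_*\nu\le(1+o(1))\,\nu_{\Gamma'},\qquad H_*\nu(\G_1^c)\le2\exp(-n^{1.15}).
\end{equation}

\subsection{Flows which translate the first coefficients}

On the interior of $\W$ consider the vector fields $V_l=\sum_i\sin(l\theta_i)\,\partial_{\theta_i}$. We have
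\[
S_{jl}:=V_ls_j=2\sum_i\sin j\theta_i\sin l\theta_i=\tfrac12(t_{j-l}-t_{j+l}).
\]
For $k\le n$ the Gram matrix $S_k=(S_{jl})_{j,l\le k}$ is positive definite. Given $e\in\R^k$, put
\[
X_{k,e}=\sum_{l\le k}(S_k^{-1}e)_l\,V_l.
\]
Then $X_{k,e}\,s_j=e_j$ for $j\le k$. Along a trajectory, all the $\theta_i$ solve the same time-dependent differential equation on $[0,\pi]$. So at time one they have been moved by a diffeomorphism $\psi$ of $[0,\pi]$, and
\begin{equation}\label{psi}
\sup|\log\psi'|\le k^{3/2}\int_0^1|S_k^{-1}e|\,du.
\end{equation}

For $\sigma\in\R^k$ let $\mu^\sigma=Z_\beta^{-1}J^{\beta-1}ds_{k+1}\cdots ds_n$ be the measure on the fibre $(s_1,\dots,s_k)=\sigma$ of $\W$. In the coordinates $s$, the time-one map $\Phi$ of $X_{k,e}$ translates the first $k$ variables. Its Jacobian between fibres is therefore its full Jacobian. Wherever the flow exists up to time one,
\begin{equation}\label{jac}
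\Phi^*\mu^{\sigma+e}=\exp\Big(\int_0^1\mathfrak d\,du\Big)\mu^\sigma,
\end{equation}
where $\mathfrak d$ is the divergence of $X_{k,e}$ with respect to $J^\beta d\theta$, evaluated along the trajectory:
\begin{equation}\label{div}
\mathfrak d=\sum_{l\le k}(S_k^{-1}e)_l\Big(\beta V_l\log J+\frac{lt_l}2\Big)-\sum_{l\le k}\big(S_k^{-1}(V_lS_k)S_k^{-1}e\big)_l.
\end{equation}
The entries of $V_lS_k$ are $O(kn)$.

The term $V_l\log J$ is not singular. Indeed, if $\varphi_a$ runs over the $2n$ angles $\pm\theta_i$, then
\[
V_l\log J=\frac18\sum_{a\ne b}(\sin l\varphi_a-\sin l\varphi_b)\cot\frac{\varphi_a-\varphi_b}2+\frac12\sum_i\sin l\theta_i\cot\theta_i.
\]
Expanding $(z^l-w^l)(z+w)/(z-w)$ and $\sin l\theta\cot\theta$ gives
\begin{equation}\label{loop}
V_l\log J=\frac n2(t_l+\eta_l)+\frac14\sum_{a=1}^{l-1}t_at_{l-a}-\frac{l-1}4t_l+\frac12\sum_{\substack{0<a<l\\a\equiv l\ (2)}}t_a.
\end{equation}

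\subsection{The fine coefficients}

\begin{lemma}\label{gram}
Uniformly for $\theta\in\G_6$ and $K<k\le n$, we have $\|S_k^{-1}\|\le e^{o(k)}$.
\end{lemma}

\begin{proof}
Given $v\in\R^k$, write $v(\varphi)=\sum v_l\sin l\varphi=Q(2\cos\varphi)\sin\varphi$, where $\deg Q<k$. Take the nodes $\varphi_l=\theta_{\lceil ln/k\rceil}$, $1\le l\le k$. Their discrepancy in $[0,\pi]$ is $O(D)$, with $D=1+kn^{-1/10}$. The numbers $2\cos\varphi_l$ are at least $n^{-41}$ apart.

For $x\in[-2,2]$, the function $\varphi\mapsto\log\max(|x-2\cos\varphi|,n^{-41})$ has total variation $O(\log n)$. Its mean is $O(1/n)$, because $\log|x-2\cos\varphi|$ has mean zero. By Koksma's inequality, its sum over the nodes is $O(D\log n)$.

So the Lagrange basis polynomials for the points $2\cos\varphi_l$ have numerators at most $e^{CD\log n}$ on $[-2,2]$, and denominators at least $e^{-CD\log n}$ in absolute value. As $\sin\varphi_l\ge n^{-21}$, we get
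\[
\max_\varphi|v(\varphi)|\le e^{CD\log n}\max_l|v(\varphi_l)|.
\]
By Parseval's identity, $|v|^2\le e^{CD\log n}\langle v,S_kv\rangle$. Finally, $D\log n=o(k)$ for $k>K$.
\end{proof}

We interpolate between sums and integrals with the measures
\[
\nu_k=\delta_1\cdots\delta_k\sum_{\sigma\in\Gamma_k}\mu^\sigma,\qquad\nu_n=\nu.
\]

\begin{lemma}\label{fine}
Let $j\le5$. There is a Markov kernel $\mathcal S$ from $\G_j$ to $\G_{j+1}$, which moves each configuration by a diffeomorphism with derivative $1+O(n^{-10})$, and satisfies $\mathcal S(\nu|_{\G_j})\le(1+o(1))\,\nu_K$. In the other direction, $\nu_K(\G_j)\le(1+o(1))\,\nu(\G_{j+1})$.
\end{lemma}

\begin{proof}
For $k=n,n-1,\dots,K+1$ in turn, choose $u$ uniformly in $[0,\delta_k)$ and apply the time-one map of $X_{k,e}$, with $e=(0,\dots,0,u)$.

Suppose that the configuration is in $\G_6$. Since $n=e^{o(k)}$, Lemma \ref{gram} and \eqref{div}--\eqref{loop} show that $|\mathfrak d|$ and $k^{3/2}|S_k^{-1}e|$ are at most $e^{o(k)}\delta_k\le R^{-k/2}$. The sum of these bounds over $k>K$ is $O(n^{-10})$. By \eqref{psi} and continuity, a configuration started in $\G_j$ thus never leaves $\G_{j+1}$, and all the flows exist.

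The grid property gives
\[
\nu_{k-1}=\delta_1\cdots\delta_k\sum_{\sigma\in\Gamma_k}\frac1{\delta_k}\int_0^{\delta_k}\mu^{\sigma+(0,\dots,0,u)}\,du.
\]
By \eqref{jac}, step $k$ sends a measure bounded by $\nu_k$ to one bounded by $\exp(R^{-k/2})\,\nu_{k-1}$. This proves the first claim.

For the second, start from $\nu_K|_{\G_j}$. For $k=K+1,\dots,n$, flow backwards until $s_k$ first belongs to the coset determined by $s_1,\dots,s_{k-1}$. By the same identity and the same estimates, this sends a measure bounded by $\nu_{k-1}$ to one bounded by $\exp(R^{-k/2})\,\nu_k$. Mass is preserved at each step.
\end{proof}

\subsection{The coarse coefficients}

In this subsection $\sigma\in\R^K$.

\begin{lemma}\label{coarse}
Let $j\le5$. There is a Markov kernel $\mathcal T$ from $\G_j$ to $\G_{j+1}$ such that, uniformly in $\sigma$,
\begin{equation}\label{dom}
\mathcal T(\mu^\sigma|_{\G_j})\le(1+o(1))\,\gamma(\sigma)\exp(n^{-1/20}|\sigma|^2)\,\mu.
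\end{equation}
It moves each configuration by a diffeomorphism with derivative $1+O(n^{-1/10})$, and with derivative $1+O(n^{-1}\log^4n)$ if $\sigma\in B$. Moreover, uniformly for $\sigma\in B$,
\begin{equation}\label{low}
\mu^\sigma(\G_2)\ge(1-o(1))\,\gamma(\sigma).
\end{equation}
\end{lemma}

\begin{proof}
On $\G_j$ we have $|t_l|\le Cl\,n^{4/5+j/100}$ for $1\le l\le2K$. In particular $S_K=n(I+O(n^{-0.13}))$ in operator norm on $\G_6$. Inserting this and \eqref{loop} in \eqref{div}, we find that on $\G_6$
\begin{equation}\label{drift}
\mathfrak d=\frac\beta2\sum_{l\le K}e_l(t_l+\eta_l)+O\big(n^{-1/10}|e|\,(1+|(s_1,\dots,s_K)|)\big).
\end{equation}
The main term is the derivative of $\log\gamma$ in the direction $e$.

Start from a point of $\G_j$ in the fibre $\sigma$, so that $|\sigma|\le C\sqrt K\,n^{4/5+j/100}$. Take $\sigma'\in B$ and $e=\sigma'-\sigma$. While the trajectory stays in $\G_6$, the right side of \eqref{psi} is at most $2K^{3/2}|e|/n$. Hence it stays in $\G_{j+1}$ up to time one, and the diffeomorphism obeys the stated bounds. By \eqref{jac} and \eqref{drift},
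\begin{equation}\label{ratio}
\frac{\Phi_*(\mu^\sigma|_{\G_j})}{\gamma(\sigma)}\le\exp\big(n^{-1/20}(1+|\sigma|^2+|\sigma'|^2)\big)\,\frac{\mu^{\sigma'}|_{\G_{j+1}}}{\gamma(\sigma')}.
\end{equation}
Define $\mathcal T$ by choosing $\sigma'$ with density proportional to $\gamma$ on $B$, and applying $\Phi$. Since $\int_B\gamma=1-o(1)$ and $\int_B\mu^{\sigma'}d\sigma'\le\mu$, we obtain \eqref{dom}.

Taking total masses in \eqref{dom}, and using Lemma \ref{gauss} and \eqref{good}, we get $\int_B\mu^\sigma(\G_1)\,d\sigma=1-o(1)$. Now take total masses in \eqref{ratio} with $j=1$, multiply by $\gamma(\sigma)$, and integrate over $\sigma\in B$. This gives \eqref{low} at the point $\sigma'$.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{general}}

Write $\Theta=\Theta_n(\Gamma)$. Summing \eqref{dom} over $\Gamma_K$ with Lemma \ref{gauss} gives, for $j\le5$,
\begin{equation}\label{sumdom}
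\mathcal T(\nu_K|_{\G_j})\le(\Theta+o(1))\,\mu.
\end{equation}
It also shows that the fibres with $\sigma\notin B$ carry mass $o(1)$ under $\nu_K|_{\G_j}$.

\emph{Proof of (i).} By \eqref{low} and Lemma \ref{fine},
\begin{equation}\label{lower}
\nu(\G_3)\ge(1-o(1))\,\nu_K(\G_2)\ge\Theta-o(1).
\end{equation}
For the upper bound, use \eqref{good} and apply Lemma \ref{fine} and \eqref{sumdom} to the grid $\Gamma'$. This gives
\[
\nu(\W)\le(1+o(1))\,\nu_{\Gamma'}(\G_1)+o(1)\le\Theta_n(\Gamma')+o(1).
\]
For fixed $k$, Lemma \ref{heat}(a) shows that the map induced by $H$ on the first $k$ coordinates tends to the identity locally uniformly, as does its inverse. The sums defining $\Theta_k$ have uniformly small tails, so $\Theta_k(\Gamma')-\Theta_k(\Gamma)\to0$. Letting $k\to\infty$ in Lemma \ref{gauss} gives $\Theta_n(\Gamma')=\Theta+o(1)$.

\emph{Proof of (ii).} By (i) and \eqref{lower}, $\nu(\G_3^c)=o(1)$. Apply $\mathcal S$ to $\nu|_{\G_3}$, discard the fibres with $\sigma\notin B$, and apply $\mathcal T$. The result has mass $\Theta-o(1)$ and is bounded by $(\Theta+o(1))\mu$. After normalization it is therefore within $o(1)$ of $\mu$ in total variation. Every configuration has been moved by a diffeomorphism with derivative $1+O(n^{-1}\log^4n)$.

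\emph{Proof of (iii).} Apply $H$ to $\nu|_E$ and discard the part outside $\G_1$, which has mass at most $2\exp(-n^{1.15})$. Then apply the kernels $\mathcal S$ and $\mathcal T$, for the grid $\Gamma'$. The result is carried by $E^+$, and by \eqref{sumdom} it is bounded by $C\mu$. \qed

\section{An application to isogeny classes}

We now prove Theorems \ref{limit} and \ref{count}. From here on $n=g$, and constants may depend on $q$.

\subsection{Some well-known facts}

Let $\mathcal H_g$ be the set of monic $h\in\Z[x]$ of degree $g$ with all roots in $[-2\sqrt q,2\sqrt q]$. We need the following consequences of the theorems of Weil, Tate and Honda; see \cite{Ta,Ho95,DH}.
\begin{itemize}
\item For each $A$ of dimension $g$ there is $h\in\mathcal H_g$ with $L_A(T)=T^gh(T^{-1}+qT)$, and $h$ determines the isogeny class. If $h$ is irreducible, then $A$ is simple.
\item The ordinary classes correspond bijectively to those $h\in\mathcal H_g$ with $p\nmid h(0)$.
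\item If $q=p$, every $h\in\mathcal H_g$ occurs.
\end{itemize}

We also use two classical facts from random matrix theory, for $\beta\in\{1,2\}$.
\begin{itemize}
\item For fixed $\vartheta\in(0,\pi)$, the process $\{(n/\pi)(\theta_i-\vartheta)\}$ under $\mu_\beta$ converges in law to $\Sine_\beta$. For $\beta=2$ see \cite[Section 3]{CHNNR}. For $\beta=1$ this is the bulk limit of the Jacobi orthogonal ensemble \cite{NW}, whose Pfaffian kernel is a Christoffel--Darboux kernel plus explicit terms of lower order \cite{AFNM}.
\item $\Sine_\beta$ is stationary, ergodic and invariant under reflection. The number of its points in an interval $I$ has variance $O(\log(2+|I|))$. These properties follow from the explicit correlation functions \cite{Me}.
\end{itemize}

\subsection{Counts of isogeny classes}\label{sec:counts}

Suppose $h=x^n+h_1x^{n-1}+\dots+h_n$ has roots $x_0+2R\cos\theta_i$. Then
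\[
P_\theta(z)=(z/R)^n\,h\big(x_0+R(z+z^{-1})\big),
\]
so $c_k-R^{-k}h_k$ depends only on $h_1,\dots,h_{k-1}$. Integer polynomials therefore form a grid $\Gamma$ with steps $R^{-k}$. Corollary \ref{interval} is Theorem \ref{general}(i) for this grid and $\beta=1$.

Now take $x_0=0$ and $R=\sqrt q$, and regard $\nu=\nu_\Gamma$ as a measure on $\mathcal H_g$. The grid is $\{c_k\in q^{-k/2}\Z\}$.

\begin{proof}[Proof of Theorem \ref{count}]
For $\beta=1$ and $k\le g$, the number $\Theta_k(\Gamma)$ is the $k$-th sum in the definition of $\Theta_q$. These sums converge by Lemma \ref{gauss}. Hence $|\mathcal H_g|\sim\Theta_qv_gq^{g(g+1)/4}$.

Fixing $h(0)$ modulo $p$ gives a grid whose last step is $p$ times larger, and does not change $\Theta_{g-1}$. So each of the $p-1$ ordinary residue classes receives a proportion $1/p+o(1)$ of the mass. This also holds for $\beta=2$.

Finally, by Poisson summation the $k$-th Riemann sum differs from $1$ by at most $2\sum_{m\ge1}\exp(-4\pi^2m^2q^k/k)$. The sum of these bounds over $k$ is less than $3\cdot10^{-34}$.
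\end{proof}

The uniformity in Theorem \ref{general} also controls congruences to large moduli. Let $u\in\Z[x]$ be monic of degree $r\le g/2$, and let $\ell\le q^{3g/16}$ be a positive integer. The condition that $u$ divides $h$ modulo $\ell$ fixes the last $r$ coefficients of $h$ modulo $\ell$ in terms of the others. It defines a $(q^{1/8},1)$-grid, whose last $r$ steps have been multiplied by $\ell$. Thus, for both values of $\beta$,
\begin{equation}\label{cong}
\nu\{h:\ u\mid h\bmod\ell\}\le C\ell^{-r}.
\end{equation}
A reducible $h$ has a factor in $\mathcal H_r$ for some $r\le g/2$, and $|\mathcal H_r|\le C4^rq^{r(r+1)/4}$. Taking $\ell=\lfloor q^{3g/16}\rfloor$ gives
\begin{equation}\label{irr}
\nu\{h\text{ reducible}\}\le C\sum_{r\ge1}\big(8q^{1/4-g/16}\big)^r=o(1).
\end{equation}

\subsection{From zeros to entire functions}

For $\theta\in\W$ and uniform $\vartheta$, the zeros of $\xi_\theta(s)=P_\theta(e^{i(\vartheta+\pi s/n)})/P_\theta(e^{i\vartheta})$ form the point process
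\[
X_\theta=\{(n/\pi)(\pm\theta_i-\vartheta)+2nk:\ i\le n,\ k\in\Z\}.
\]
It is stationary with intensity one. Let $Q_\theta$ be its law. The next lemma plays the role of \cite[Theorem 1.2]{CHNNR}, with the variance hypothesis there replaced by the random height. The mean value identity in its proof is the one behind the Cauchy law of Aizenman and Warzel \cite{AW}; see also \cite{NN}.

\begin{lemma}\label{function}
Let $\theta=\theta^{(n)}$ be deterministic, with $n\to\infty$. If $Q_\theta\to\Sine_\beta$, then $\xi_\theta\to\xi_\beta$ in law.
\end{lemma}

\begin{proof}
By the product formula for the sine, $\xi_\theta$ is given by \eqref{xi} with $X_\theta$ in place of $\Sine_\beta$. The products over $|x|\le A$ converge in law, by the continuous mapping theorem. Since $\E\sum_{|x|>A}x^{-2}=2/A$, it suffices to prove that the principal value $\sum_{|x|>A}1/x$ tends to zero in probability, as $n\to\infty$ and then $A\to\infty$.

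Put $y=\sqrt A$ and $m=\pi^{-1}\sum_{x\in X_\theta}(x-iy)^{-1}$, again a principal value. Then $m=iG(e^{i\vartheta-\pi y/n})$, where
\[
G(z)=\frac1{2n}\sum_{j,\pm}\frac{e^{\pm i\theta_j}+z}{e^{\pm i\theta_j}-z}.
\]
As $G(0)=1$, the mean value property gives $\E e^{itm}=e^{-t}$. Hence, for $0\le t\le1$,
\[
\E\big[e^{-t\Im m}(1-\cos(t\Re m))\big]=\E e^{-t\Im m}-e^{-t}.
\]
As $n\to\infty$, the variable $\Im m=\pi^{-1}\sum y/(x^2+y^2)$ converges in law to the same sum over $\Sine_\beta$, the tails being uniformly small in $L^1$. That sum tends to $1$ in probability as $y\to\infty$. Integrating the last display over $t$, we deduce that $\Re m\to0$ in probability in the iterated limit.

Finally,
\[
\sum_{|x|>A}\frac1x=\pi\Re m-\sum_{|x|\le A}\frac x{x^2+y^2}+\sum_{|x|>A}\frac{y^2}{x(x^2+y^2)}.
\]
The last sum has $L^1$ norm at most $1/A$. The middle one converges in law to the same sum over $\Sine_\beta$. By partial summation and the variance bound, this has $L^1$ norm $O(y^{-1}\sqrt{\log A})$.
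\end{proof}

\subsection{The limiting zeta function of an isogeny class}

\begin{proposition}\label{local}
For every neighbourhood $\mathcal U$ of $\Sine_\beta$, we have $\nu\{Q_\theta\notin\mathcal U\}\to0$. If $\beta=2$, this mass is at most $e^{-ag}$ for large $g$, with $a=a(\mathcal U)>0$.
\end{proposition}

\begin{proof}
We may assume that $\mathcal U$ is defined by finitely many conditions $|\Lambda_f(Q)-\Lambda_f(\Sine_\beta)|<\varepsilon$. Here $\Lambda_f(Q)=\E_Q\exp(-\sum_xf(x))$, with $f\ge0$ continuous and compactly supported. Let $\mathcal U'$ be defined in the same way with $\varepsilon/2$.

Suppose $\theta\in\{\theta'\}^+$, with diffeomorphism $\psi$. Extend $\psi$ to an odd map with $\psi(\varphi+2\pi)=\psi(\varphi)+2\pi$. Then $\psi(\vartheta)$ is within $o(1)$ of uniform in total variation. The process $X_\theta$ at height $\psi(\vartheta)$ is obtained from $X_{\theta'}$ at height $\vartheta$ by moving each point $x$ by $o(1+|x|)$. Both processes have intensity one, so $\Lambda_f(Q_\theta)-\Lambda_f(Q_{\theta'})=o(1)$ uniformly. Theorem \ref{general}(iii) now gives
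\[
\nu\{Q_\theta\notin\mathcal U\}\le C\mu_\beta\{Q_\theta\notin\mathcal U'\}+\exp(-g^{1.1}).
\]

Under $\mu_\beta$, the random law $Q_\theta$ lies in the compact set of stationary laws with intensity at most one. Its mean tends to $\Sine_\beta$, by the bulk limit recalled above. An ergodic law is an extreme point of this set, so $Q_\theta\to\Sine_\beta$ in probability.

For $\beta=2$ the angles form a determinantal process with exactly $g$ points. Adding or removing one point, with the scaling kept fixed, changes $\Lambda_f(Q_\theta)$ by $O(1/g)$. Pemantle and Peres \cite{PP} proved that a functional of such a process which changes by at most $1$ under this operation deviates from its mean by $t$ with probability at most $2e^{-t^2/(8g)}$. This gives the exponential bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
The probability measure in the theorem is the normalized restriction of $\nu$ to a subset of $\mathcal H_g$. This subset contains the ordinary classes, so its mass is bounded below. Simplicity follows from \eqref{irr}, and the convergence of the zeros from Proposition \ref{local}.

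By Lemma \ref{function}, every neighbourhood of the law of $\xi_\beta$ contains the law of $\xi_\theta$ as soon as $g$ is large and $Q_\theta$ lies in a suitable neighbourhood of $\Sine_\beta$. This proves the last claim.
\end{proof}

\section{An application to principally polarized varieties}\label{sec:pp}

We turn to Theorem \ref{pp}, and take $\beta=2$. The number of varieties in a class is $J$ times an Euler product, up to a constant and a power of $g$. We show that this product is almost always $e^{o(g)}$, which is too small to affect the exponential bound in Proposition \ref{local}.

\subsection{Well-known facts about polarizations}

Let $h\in\mathcal H_g$ correspond to a simple ordinary class. Put $\O^+=\Z[x]/(h)$ and $\O=\O^+[F]/(F^2-xF+q)=\Z[F,V]$. Their fields of fractions are a totally real field $\K^+$ and a CM extension $\K$. Let $\zeta_\O$ and $\zeta_{\O^+}$ be the Euler products over the maximal ideals of the two orders, and let $L(h)$ be the value of $\zeta_\O/\zeta_{\O^+}$ at $1$. Let $N(h)$ be the number of principally polarized varieties in the class with endomorphism ring $\O$.

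The next lemma is essentially contained in the work of Howe \cite{Ho22}.

\begin{lemma}\label{mass}
With $\kappa_g=(2\pi)^{-g}q^{g(g+1)/4}$ and $g\ge2$, we have $N(h)\le g^C\kappa_gJ\,L(h)$. If $\K/\K^+$ ramifies at a finite prime where $\O^+$ is maximal, then also $N(h)\ge g^{-C}\kappa_gJ\,L(h)$.
\end{lemma}

\begin{proof}
The order $\O$ is Gorenstein, and its trace dual is generated by the totally imaginary element $((F-V)h'(x))^{-1}$. By the equivalence of Deligne and Howe \cite{Ho95}, the objects counted by $N(h)$ correspond to pairs $(I,a)$. Here $I$ is an invertible $\O$-ideal, and $a\in\K^+$ has prescribed signs and satisfies $I\bar I=a\O$. The pairs $(I,a)$ and $(bI,b\bar ba)$ are identified.

Consider the norm map from $\Pic\,\O$ to the narrow Picard group of $\O^+$. Either $N(h)=0$, or $N(h)$ is the order of its kernel times the index of the norms of units of $\O$ in the totally positive units of $\O^+$. The second case occurs if the map is onto. By class field theory its cokernel has order at most $2$, and is trivial under the ramification hypothesis. Thus a nonzero $N(h)$ is within a factor $2$ of $|\Pic\,\O|/|\Pic\,\O^+|$.

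The class number formula for orders \cite{JP} gives
\[
\frac{|\Pic\,\O|}{|\Pic\,\O^+|}=\frac{Qw}{(2\pi)^g}\Big|\frac{{\rm disc}\,\O}{{\rm disc}\,\O^+}\Big|^{1/2}L(h),
\]
where $Q\in\{1,2\}$ is the unit index and $w=O(g^2)$ is the number of roots of unity in $\O$. The ratio of discriminants is ${\rm disc}(h)\prod_i(4q-x_i^2)=q^{g(g+1)/2}J^2$, the $x_i$ being the roots of $h$.
\end{proof}

\subsection{The size of the Euler product}

\begin{lemma}\label{euler}
Under GRH, $|\log L(h)|\le Cg$ for every such $h$. Outside a set of $\nu$-mass at most $\exp(-\frac12g\sqrt{\log g})$, we have $|\log L(h)|=o(g)$ uniformly.
\end{lemma}

\begin{proof}
Let $\chi$ be the quadratic character of $\K/\K^+$. We have $\log|{\rm disc}\,\O|=O(g^2)$. The prime ideal theorem under GRH \cite{LO} therefore gives
\[
\sum_{N\mathfrak p\le y}\chi(\mathfrak p)\log N\mathfrak p=O\big(\sqrt y\,\log y\,(g^2+g\log y)\big).
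\]
By partial summation, the rational primes $\ell>g^5$ contribute $O(1)$ to $\log L(1,\chi)$. The Euler factors of $L(h)$ and $L(1,\chi)$ differ only at the $O(g^2)$ primes dividing ${\rm disc}\,\O$, and the logarithm of each factor is $O(g/\ell)$. So these primes $\ell>g^5$ also contribute $O(1)$ to $\log L(h)$.

The maximal ideals $\mathfrak p$ of $\O^+$ above $\ell$ correspond to the distinct irreducible factors of $h$ modulo $\ell$. Each contributes a factor $1$ or $(1\pm1/N\mathfrak p)^{-1}$. The factors of degree at least two contribute $O(\min(\log g,g/\ell^2))$ to the logarithm. If $r_\ell\le\min(\ell,g)$ is the number of distinct roots of $h$ modulo $\ell$, we get
\[
|\log L(h)|\le C\sqrt g\log g+2\sum_{\ell\le g^5}\frac{r_\ell}\ell\le\frac{Cg}{\log g}+C\max_{\ell\le g^5}r_\ell.
\]
This proves the first claim. Now let $r=\lceil g/\sqrt{\log g}\rceil$. By \eqref{cong}, the set where some $r_\ell$ with $\ell\le g^5$ is at least $r$ has mass at most
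\[
C\sum_{\ell\le g^5}\binom\ell r\ell^{-r}\le\frac{Cg^5}{r!}\le\exp\big(-\tfrac12g\sqrt{\log g}\big).\qedhere
\]
\end{proof}

\subsection{The limiting zeta function of a polarized variety}

\begin{proof}[Proof of Theorem \ref{pp}]
Fix a prime $\ell_0\nmid2q$ and an integer $b$ with $b^2\equiv4q\pmod{\ell_0^2}$. The conditions
\[
h'(b)\equiv1\pmod{\ell_0},\qquad h(b)\equiv\ell_0\pmod{\ell_0^2},\qquad h(0)\equiv1\pmod p
\]
define a grid in which only the last two steps are enlarged, by bounded factors. By Theorem \ref{general}(i) and \eqref{irr}, the irreducible $h$ satisfying them have $\nu$-mass bounded below.

Each such $h$ defines a simple ordinary class. By Hensel's lemma it has a root $x_0\in\Z_{\ell_0}$ which is simple modulo $\ell_0$, and $x_0^2-4q$ has valuation one. So the ramification hypothesis of Lemma \ref{mass} holds. Put $\kappa'_g=\kappa_gZ_2\,q^{g(g+1)/4}$. Lemmas \ref{mass} and \ref{euler} give
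\[
\sum_hN(h)\ge\kappa'_g\,e^{-o(g)}.
\]
For a neighbourhood $\mathcal U$ of $\Sine_2$, the same lemmas and Proposition \ref{local} give
\[
\sum_{h:\ Q_\theta\notin\mathcal U}N(h)\le\kappa'_g\Big(e^{o(g)-ag}+e^{Cg-\frac12g\sqrt{\log g}}\Big).
\]
The ratio of the two sums tends to zero. This proves the convergence of the zeros, and Lemma \ref{function} gives $\xi_A\to\xi_2$.
\end{proof}

\end{document}
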